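\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks[1]
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newcommand{\conn}{\longrightarrow}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mE}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\pc}{p_\mathrm{c}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Proof}[1]{\paragraph{\it #1}}
\newcommand{\QED}{\hspace*{\fill}\rule{7pt}{7pt}\smallskip}

\title{Beyond the mean-field bounds for oriented percolation in $2+1$ space-time dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical nearest-neighbor oriented percolation in $2+1$ dimensions, the hyperscaling inequality bounds the survival probability $\theta_t$ from below by a multiple of $1/t$, which is the mean-field rate. We prove that this bound is not sharp, even up to powers of $\log t$: the sum $\sum_{t\le T}\theta_t$ is at least $\exp(c(\log T)^{1/3})$ for all large $T$. The mean-field laws for the cluster volume and the susceptibility fail by a factor of the same form. In particular, if the expected power laws hold with at most logarithmic corrections, then $\rho<1$, $\delta>2$ and $\gamma>1$. The proof uses a restart argument to show that it is costly for a path to stay in a half-space. We do not obtain an unconditional improvement by a power of $t$.
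\end{abstract}

\section{Introduction and the main results}
Oriented percolation is the basic model of a phase transition into an absorbing state. Two methods give access to its critical behavior. In high dimensions there is the lace expansion (see, e.g., \cite{hh13,ny93}). In one spatial dimension there is planarity, which yields the box-crossing property \cite{dctt18} and hyperscaling \cite{s18}. Neither method applies in two spatial dimensions, the setting of the channel-flow experiment of \cite{st16}. That case is the subject of this paper.

The vertices of the model are the pairs $(x,t)\in\Z^2\times\Z_+$ with $\|x\|_1+t$ even. There is a bond from $(x,t)$ to $(y,t+1)$ whenever $\|x-y\|_1=1$, and the bonds are independently occupied with probability $p$. We write $u\conn v$ if $u=v$ or an oriented path of occupied bonds leads from $u$ to $v$. For a vertex or a set of vertices $X$, we write $X\conn t$ if such a path leads from $X$ to some vertex at time $t$. Let $o=(0,0)$ be the space-time origin, and let
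\begin{align}
\cC=\{v:o\conn v\},&&\cC_t=\{x:o\conn(x,t)\}.
\end{align}
The survival probability, the two-point function, the mean population and the susceptibility are
\begin{align}
\theta_t=\mP(o\conn t),&&\tau(x,t)=\mP(o\conn(x,t)),&&\chi_t=\mE|\cC_t|,&&\chi(p)=\sum_{t\ge0}\chi_t.
\end{align}
The critical point $\pc\in(0,1)$ is the threshold for $\lim_t\theta_t>0$. It is also the threshold for $\chi(p)=\infty$ \cite{ab87}, and $\chi(\pc)=\infty$ \cite{an84}. Unless another parameter is displayed, we take $p=\pc$.

We recall three elementary facts; see \cite{s02,s18}. First, $\chi_{s+t}\le\chi_s\chi_t$, so the divergence of $\chi(\pc)$ forces
\begin{align}\label{eq:chi1}
\chi_t\ge1\qquad(t\ge0).
\end{align}
Second, the law of the bonds is invariant under time reversal. Cutting a connection at its middle therefore gives
\begin{align}\label{eq:tau}
\tau(x,t)\le\theta_{\lfloor t/2\rfloor}^2.
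\end{align}
Third, only $(2t+1)^2$ sites can be reached at time $2t$. Hence $1\le\chi_{2t}\le(2t+1)^2\theta_t^2$, that is,
\begin{align}\label{eq:trivial}
\theta_t\ge\frac1{2t+1}.
\end{align}

It is expected that there are critical exponents such that
\begin{align}\label{eq:exponents}
\theta_t\approx t^{-\rho},&&\mP(|\cC|\ge n)\approx n^{-1/\delta},&&\chi(p)\approx(\pc-p)^{-\gamma}.
\end{align}
Their mean-field values are $\rho=1$, $\delta=2$ and $\gamma=1$, whereas numerical work in $2+1$ dimensions gives $\rho\approx0.451$ and $\gamma\approx1.60$ \cite{o04}. Let $\eta$ and $\nu$ be the growth exponents of $\chi_t$ and of the gyration radius. The hyperscaling inequality $2\nu\ge\eta+2\rho$ of \cite{s02} shows that $\rho,\eta,\nu$ cannot all take their mean-field values $1,0,\frac12$. But it does not say which of them differs. It is satisfied by $\rho=1$, $\eta=0$, $\nu=1$, which describes clusters that live as long as a critical branching process and spread linearly. As far as we know, \eqref{eq:trivial} has so far been the best lower bound on $\theta_t$ in this dimension.

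Our result is that each of the three mean-field laws fails, by more than any power of the logarithm.

\begin{thm}\label{thm:main}
Consider nearest-neighbor oriented percolation in $2+1$ dimensions. There is a constant $c>0$ such that the following holds with
\begin{align}
E(T)=\exp\big(c(\log T)^{1/3}\big).
\end{align}
\begin{enumerate}[(i)]
\item
For all large $T$, and for all $p<\pc$ close enough to $\pc$,
\begin{align}\label{eq:main}
\sum_{t=0}^T\theta_t\ge E(T),&&\sum_{t=0}^\infty\theta_t(p)\ge E\Big(\frac1{\pc-p}\Big).
\end{align}
\item
For all large $T$, each of the quantities
\begin{align}\label{eq:three}
\max_{t\le T}\,t\theta_t,&&\max_{n\le T^2}\sqrt n\,\mP(|\cC|\ge n),&&\sup_{1/T\le\vep\le\pc/2}\vep\,\chi(\pc-\vep)
\end{align}
is at least $E(T)$.
\end{enumerate}
In particular, if a power law in \eqref{eq:exponents} holds up to powers of the logarithm, then its exponent satisfies the corresponding strict inequality $\rho<1$, $\delta>2$ or $\gamma>1$.
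\end{thm}

\paragraph{Remark:}
\begin{enumerate}
\item
The sums in \eqref{eq:main} are expected lifetimes of the cluster, truncated in the first case. In mean-field theory they are of order $\log T$ and $\log(1/(\pc-p))$. No assumption on the existence of exponents is made in (i) or (ii).
\item
The theorem falls short of what should be true. One expects $E(T)$ to be a power of $T$. If $\approx$ in \eqref{eq:exponents} allows arbitrary subpolynomial corrections, as it does in \cite{s18}, then the strict inequalities do not follow from our bounds. Part (ii) gives pointwise bounds only along sequences of scales. We prove nothing in $3+1$ dimensions, and we do not prove the hyperscaling equality.
\item
The closest earlier work concerns unoriented percolation on $\Z^3$, where the counterpart of \eqref{eq:trivial} is the bound $\pi(n)\ge c/n$ on the one-arm probability. Guo, Li and Zeng \cite{glz26} report that $n\pi(n)\to\infty$, and announce an improvement by a power of $n$, to appear in a companion paper. The arguments in \cite{glz26} use an inequality of Feng \cite{f26}, which compares a cluster conditioned to be large with the cluster of a fixed path in fresh bonds. Its proof uses the symmetry of unoriented connections, and we do not know an oriented version.

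We borrow from these papers the idea that a long path provides many independent starting points. We obtain such points by restarting the process at a particle that is still alive, a classical device for the supercritical phase \cite{d84}, and we count them by Wald's identity.
\item
The proof goes as follows. Suppose that $G=\sum_{t\le T}\theta_t$ is small. Criticality then implies that a surviving cluster contains a path staying in a given half-space, with conditional probability at least of order $G^{-2}$. On the other hand, by symmetry, about half of the surviving clusters start out in the wrong direction. We show that such a cluster contains enough fresh starting points to turn around, with the same order of probability as if it had started correctly. So moving the wall away gains a constant factor, and this can be repeated on many scales. The scales must be separated by a power of $G$, which is why we do not reach a power of $T$.
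\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}
Throughout, $C$ denotes absolute constants that may change from line to line. Fix a large integer $T$, and put
\begin{align}
G=\sum_{t=0}^T\theta_t.
\end{align}
By \eqref{eq:trivial} and the monotonicity of $\theta_t$,
\begin{align}\label{eq:apriori}
\frac1{2t+1}\le\theta_t\le\frac G{t+1}\qquad(0\le t\le T).
\end{align}
Also $G\ge\frac12\log T$, so $G$ is large. In proving the first inequality in \eqref{eq:main} we may assume that $G\le\sqrt T/100$. Then
\begin{align}
L=\Big\lfloor\frac T{50G}\Big\rfloor\ge\sqrt T.
\end{align}
Let $K$ be the smallest multiple of $12$ that is at least $G^5$, and set
\begin{align}
r_i=K^i,&&a_i=\sum_{t=r_i}^{r_{i+1}-1}\theta_t.
\end{align}
If $r_{i+1}\le T$, then \eqref{eq:apriori} gives
\begin{align}\label{eq:ai}
1\le\tfrac13\log K\le a_i\le G.
\end{align}
Finally, for $k\ge0$, define the probability of surviving with a wall at distance $k$:
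\begin{align}
f(k)=\mP\big(o\conn L\text{ by a path contained in }\{x_1\ge-k\}\big).
\end{align}
This is nondecreasing in $k$, and $f(k)\le\theta_L\le G/L$.

The theorem is deduced from the following lemma.

\begin{lmm}\label{lmm:main}
For $T$ large enough, the following holds.
\begin{enumerate}[(i)]
\item
$f(0)\ge1/(80GL)$.
\item
For every $i\ge3$ with $r_{i+2}\le L$,
\begin{align}\label{eq:gain}
f(r_{i+2})\ge\Big(1+\frac1{8400}\cdot\frac{a_{i+1}}{a_i+a_{i+1}}\Big)f(r_{i-3}).
\end{align}
\end{enumerate}
\end{lmm}

\Proof{Proof of Theorem~\ref{thm:main}(i) assuming Lemma~\ref{lmm:main}.}
Let $I$ be the largest integer with $r_I\le L$, and let $b_i=a_{i+1}/(a_i+a_{i+1})$. By Lemma~\ref{lmm:main}(i), $f(k)/f(0)\le80G^2$ for all $k$. The inequalities \eqref{eq:gain} telescope along each residue class of $i$ modulo $5$. Therefore
\begin{align}
\prod_{i=3}^{I-2}\Big(1+\frac{b_i}{8400}\Big)\le(80G^2)^5,&&\text{and so}&&\sum_{i=3}^{I-2}b_i\le C\log G.
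\end{align}
By \eqref{eq:ai}, any $\lceil\log_2G\rceil+1$ consecutive indices in this sum include one with $a_{i+1}\ge a_i/2$, and hence with $b_i\ge1/3$. It follows that $I\le C(\log G)^2$. Consequently
\begin{align}
\tfrac12\log T\le\log L\le(I+1)\log K\le C(\log G)^3,
\end{align}
which is the first inequality in \eqref{eq:main}.

For $p<\pc$, keep each $\pc$-occupied bond independently with probability $p/\pc$. A given path of length $t$ is kept with probability $(p/\pc)^t$, so $\theta_t(p)\ge(p/\pc)^t\theta_t$. Summing over $t\le1/(\pc-p)$ and decreasing $c$ gives the second inequality.
\QED

\Proof{Proof of Theorem~\ref{thm:main}(ii).}
Let $A$ be the maximum of $1$ and one of the quantities in \eqref{eq:three}. We show in each case that
\begin{align}\label{eq:GA}
G\le CA^2(\log T)^2.
\end{align}
Together with part (i), this proves the claim with a smaller $c$. For the first quantity, \eqref{eq:GA} is immediate.

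For the second quantity we use the recursion of Kozma and Nachmias \cite{kn09}. If $|\cC|<n$, then $|\cC_s|<n/t$ for some $s\in[t,2t)$. Applying the Markov property at the first such time, we obtain
\begin{align}
\theta_{3t}\le\mP(|\cC|\ge n)+\frac nt\,\theta_t^2.
\end{align}
Let $B=216A^2$, and suppose that $t\le T$ and $\theta_t\le B/t$. With $n=t^2/(6B)$, both terms on the right are at most $B/(6t)$. Hence $\theta_{3t}\le B/(3t)$. By induction over powers of $3$ and monotonicity, $\theta_t\le3B/t$ for $1\le t\le T$. This gives \eqref{eq:GA}.

For the third quantity we use the relative-entropy method of \cite{dm23,h22}. Let $3\le t\le T$ and $\vep=4A(\log t)/t$, so that $\vep\ge1/T$. We claim that
\begin{align}\label{eq:claim}
\theta_t\le CA\vep,
\end{align}
which again gives \eqref{eq:GA}. This is trivial if $\vep>\pc/2$. Otherwise, let $p=\pc-\vep$, so that $\chi(p)\le A/\vep=t/(4\log t)$. There is an $s$ with $1\le s\le e\chi(p)$ and $\chi_s(p)\le1/e$, since otherwise the sum defining $\chi(p)$ would exceed $\chi(p)$. By submultiplicativity,
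\begin{align}
\theta_t(p)\le\chi_s(p)^{\lfloor t/s\rfloor}\le e^{1-t/(e\chi(p))}\le\frac et.
\end{align}
Now explore $\cC$ up to time $t$ by revealing the four bonds that leave each vertex reached. By the chain rule, the relative entropy of the law of this exploration at $p$, with respect to its law at $\pc$, is at most
\begin{align}
4\chi(p)\,\frac{\vep^2}{\pc(1-\pc)}\le CA\vep.
\end{align}
Relative entropy dominates the squared Hellinger distance. Therefore $(\sqrt{\theta_t}-\sqrt{\theta_t(p)})^2\le CA\vep$, and \eqref{eq:claim} follows.
\QED

\bigskip

It remains to prove Lemma~\ref{lmm:main}.

\Proof{Proof of Lemma~\ref{lmm:main}(i).}
We use Hammersley's finite-size criterion \cite{h57}, in the form of \cite{dct16}. Let $S$ be the set of vertices $(x,s)$ with $\|x\|_\infty\le2L$ and $s\le T$. Let $\partial S$ consist of those with $\|x\|_\infty=2L$ or $s=T$, and put
\begin{align}
\varphi=4\sum_{v\in\partial S}\mP(o\conn v\text{ in }S).
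\end{align}
Cutting a path at the first bond that leaves $S$ shows that, for every $n$,
\begin{align}
\sum_{t\le n}\chi_t\le|S|+\varphi\sum_{t\le n}\chi_t.
\end{align}
Since $\chi(\pc)=\infty$, we must have $\varphi\ge1$.

By \eqref{eq:tau} and \eqref{eq:apriori}, the vertices at time $T$ contribute at most
\begin{align}
4(4L+1)^2\Big(\frac{2G}T\Big)^2\le\frac{400L^2G^2}{T^2}\le0.16
\end{align}
to $\varphi$. There are $16L$ sites $x$ with $\|x\|_\infty=2L$, and none of them is reached before time $2L$. If $o\conn(x,s)$ in $S$ for such an $x$, then $o\conn s-L$. Moreover, the last $L$ steps of the path, read backwards, stay in a half-space whose boundary contains $x$. These two events are independent. By time reversal and the lattice symmetries, they have probabilities $\theta_{s-L}$ and $f(0)$. Summing over $x$ and $s$, we get
\begin{align}
1\le\varphi\le0.16+64LG\,f(0),
\end{align}
which implies the claim.
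\QED

\bigskip

For part (ii) we need some terminology. The \emph{lifetime} of a vertex $v=(x,s)$ is
\begin{align}
\ell(v)=\inf\{u\ge1:v\conn s+u\text{ fails}\}.
\end{align}
Thus $\mP(\ell(v)>u)=\theta_u$. We say that $v$ is \emph{alive} at the times $s,\dots,s+\ell(v)-1$. The \emph{cone} of $v$ is the set of all bonds, occupied or not, that lie on an oriented path from $v$.

We will reveal bonds by adaptive procedures, possibly using additional independent randomness. Each procedure selects a bounded number $N$ of vertices $v_1,\dots,v_N$, called \emph{trials}. It does so in such a way that, when a trial is selected, no bond of its cone has been revealed. Suppose that for each vertex $v$ we are given a function $F_v\ge0$ of the bonds in the cone of $v$. Conditioning on what has been revealed at each selection gives Wald's identity
\begin{align}\label{eq:wald}
\mE\sum_{h=1}^NF_{v_h}=\mE\sum_{h=1}^N\big(\mE F_v\big)\big|_{v=v_h}.
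\end{align}

The first application of \eqref{eq:wald} says that a narrow set is unlikely to survive for long. A union bound would give a factor $r^2$ below, and we need the factor $r$. By a square of side $r$ we mean a translate of $\{1,\dots,r\}^2$.

\begin{lmm}\label{lmm:box}
Let $1\le r\le t\le T$ and $s\ge0$. For every square $\Lambda$ of side $r$,
\begin{align}
\mP\big(\Lambda\times\{s\}\conn s+t\big)\le\frac{25G^2r}t.
\end{align}
\end{lmm}

\Proof{Proof.}
Let $Z_u$ be the set of sites at time $u$ that are reached from some vertex at time $0$. By time reversal, the probability in question equals $W=\mP(Z_t\cap\Lambda\ne\emptyset)$, after translating $\Lambda$ to match the parity if necessary.

Reveal the bonds in the order of time. At each time $u\in[t-r,t)$, check whether no earlier trial is alive and $Z_u$ contains a site within $\ell^\infty$-distance $r$ of $\Lambda$. If so, select the first such site, at time $u$, as a trial.

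If $Z_t\cap\Lambda\ne\emptyset$, then a site is available at each of these $r$ times. Hence some trial is alive at each of them, and $\sum_h\min\{\ell(v_h),r\}\ge r$. Since $\mE\min\{\ell(v),r\}\le G$, \eqref{eq:wald} yields
\begin{align}\label{eq:box1}
rW\le G\,\mE N.
\end{align}

Let $F_v$ be the number of vertices at time $t$ that are reached from $v$. At most one trial is alive at time $t$. The sites it reaches belong to $Z_t$ and lie in the square of side $5r$ concentric with $\Lambda$. A given site belongs to $Z_t$ with probability at most $\theta_t$. Moreover, $\mE F_v\ge1$ by \eqref{eq:chi1}. So \eqref{eq:wald} also yields
\begin{align}\label{eq:box2}
\mE N\le\mE\sum_{h=1}^NF_{v_h}\le25r^2\theta_t.
\end{align}
The claim follows from \eqref{eq:box1}, \eqref{eq:box2} and $\theta_t\le G/t$.
\QED

\bigskip

The next lemma says that a cluster rarely offers a path on each side of a thin slab.

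\begin{lmm}\label{lmm:both}
Let $4\le t\le T$ and $1\le k\le j\le t/2$ be integers. Let $U$ be the event that $o\conn t$ by a path in $\{x_1\ge-k\}$, and let $U'$ be the event that $o\conn t$ by a path in $\{x_1\le k\}$. Then
\begin{align}
\mP(U\cap U')\le\frac{CG^4}t\Big(\frac kj+\frac jt\Big).
\end{align}
\end{lmm}

\Proof{Proof.}
Take paths $\omega$ and $\omega'$ that realize $U$ and $U'$. Let $n=\lfloor t/2\rfloor$, and let $(x,s)$ be the last common vertex of the two paths with $s\le n$. Necessarily $|x_1|\le k$.

Suppose first that $s>n-j$. Then $\omega$ passes through a vertex $(y,n)$ with $|y_1|\le2j$. By \eqref{eq:tau} and \eqref{eq:apriori}, this case has probability at most
\begin{align}
(4j+1)(2n+1)\,\theta_{\lfloor n/2\rfloor}^2\,\theta_{t-n}\le\frac{CG^3j}{t^2}.
\end{align}

Suppose next that $s\le n-j$. Then the events $o\conn(x,s)$, $(x,s)\conn t$ and $(x,s)\conn s+j$ occur on disjoint sets of bonds; we use $\omega$ for the first two and $\omega'$ for the third. By the BK inequality \cite{bk85}, this case has probability at most
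\begin{align}
\sum_{s=0}^n(2k+1)(2s+1)\,\theta_{\lfloor s/2\rfloor}^2\,\theta_{t-s}\,\theta_j
\le\frac{CG^3k}{tj}\sum_{s=0}^n\theta_{\lfloor s/2\rfloor}\le\frac{CG^4k}{tj}.
\end{align}
Here we used $(2s+1)\theta_{\lfloor s/2\rfloor}\le4G$.
\QED

\Proof{Proof of Lemma~\ref{lmm:main}(ii).}
Set
\begin{align}
k=r_{i-3},&&m=2r_i,&&t_0=\tfrac13r_{i+1},&&t_1=\tfrac13r_{i+2},&&n=\lceil G\rceil.
\end{align}
Since $12$ divides $K$, both $t_0$ and $t_1$ are multiples of $2m$. We call $t_0,t_0+2m,\dots,t_1-2m$ the \emph{grid times}. Let $U$ and $U'$ be the events of Lemma~\ref{lmm:both} for this $k$ and for $t=t_0$.

Tile $\Z^2$ by squares of side $m$, and color them with $25$ colors, periodically with period $5m$ in each coordinate. For a square $Q$, let $Q^+$ be the concentric square of side $5m$. Then the sets $Q^+$ are disjoint for distinct squares $Q$ of the same color. For each grid time $s$, let $\kappa_s$ be a uniformly random color, independent of everything else.

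Call a square $Q$ \emph{active} at time $s$ if $(\cC_s\cap Q)\times\{s\}\conn s+m$. Call a grid time $s$ \emph{good} if $U$ fails and at least $n$ squares of color $\kappa_s$ are active at time $s$.

\medskip
\noindent\emph{Step 1: the expected number of good times.}
Fix a grid time $s$. Lemma~\ref{lmm:both} with $j=r_{i-1}$ gives
\begin{align}
\mP(U\cap U')\le\frac{CG^4}{K^2t_0}=\frac{CG^4}{Kt_1}\le\frac1{14t_1}\le\frac{\theta_{3s}}2,
\end{align}
because $K\ge G^5$ and $G$ is large. The reflection $x_1\mapsto-x_1$ exchanges $U$ and $U'$. Hence
\begin{align}\label{eq:wrong}
\mP(U^c,~o\conn3s)\ge\frac12\big(\theta_{3s}-\mP(U\cap U')\big)\ge\frac{\theta_{3s}}4.
\end{align}

Let $Y_s$ be the number of squares, of all colors, that are active at time $s$. It is determined by the bonds up to time $s+m$. The set $\cC_{s+m}$ is covered by $Y_s$ squares of side $3m$. If $o\conn3s$, then $\cC_{s+m}$ is nonempty and survives for a further time $s$. By the Markov property and Lemma~\ref{lmm:box},
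\begin{align}\label{eq:spread}
\mP(Y_s<25n,~o\conn3s)\le\theta_s\cdot25n\cdot\frac{75G^2m}s\le\frac{CG^4}K\,\theta_{3s}\le\frac{\theta_{3s}}8.
\end{align}
Here we used $m/s\le6/K$ and $\theta_s\le7G\theta_{3s}$, the latter by \eqref{eq:apriori}.

If $Y_s\ge25n$, then some color has at least $n$ active squares, and $\kappa_s$ is that color with probability at least $1/25$. By \eqref{eq:wrong} and \eqref{eq:spread}, $s$ is therefore good with probability at least $\theta_{3s}/200$. Since $\theta_{3s}\ge\theta_u$ for $3s\le u<3s+6m$, summing over the grid times gives
\begin{align}\label{eq:good}
\mE\,\#\{\text{good times}\}\ge\frac1{200}\cdot\frac1{6m}\sum_{u=3t_0}^{3t_1-1}\theta_u=\frac{a_{i+1}}{1200\,m}.
\end{align}

\medskip
\noindent\emph{Step 2: selection of the trials.}
Reveal all bonds up to time $t_0$. If $U$ occurs, stop with $N=0$. Otherwise proceed in rounds, the first of which starts at $t_0$. When a round starts at a grid time $s$, the revealed bonds are exactly those that end at a time at most $s$.

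In the round, go through the squares $Q$ of color $\kappa_s$ that meet $\cC_s$, in a fixed order. For each such $Q$, reveal the bonds that start in $Q^+\times[s,s+2m)$, one time level after another. At each time $u\in[s,s+m)$, before revealing the bonds that start at time $u$, check the following two conditions:
\begin{itemize}
\item
some vertex at time $u$ is reached from $(\cC_s\cap Q)\times\{s\}$;
\item
no trial selected for $Q$ in this round is alive at time $u$.
\end{itemize}
If both hold, select the first such vertex as a trial.

Call a trial \emph{long} if its lifetime exceeds $m$, and \emph{short} otherwise. Paths from $Q\times\{s\}$ stay in $Q^+$ up to time $s+2m$. So the bonds revealed for $Q$ determine its trials and tell which of them are long. A long trial is the last one selected for its square. When a square has produced a long trial, skip the remaining squares.

After the round, reveal all bonds in the order of time, up to the first later grid time at which no trial is alive, and start the next round there. If there is no such grid time, stop.

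We check that the cone of each trial is unrevealed when the trial is selected. Consider a trial for $Q$ at time $u$, in the round that starts at $s$. The bonds of its cone that start before time $s+2m$ start in $Q^+$, at times at least $u$. The bonds revealed so far start before time $s$, or in $Q^+$ before time $u$, or outside $Q^+$ before time $s+2m$. None of them is in the cone, so \eqref{eq:wald} applies.

Note also that no trial except possibly the last is alive at time $t_1$. Indeed, a short trial is dead by time $s+2m\le t_1$. A long trial is followed by another trial only if it is dead at a later grid time.

\medskip
\noindent\emph{Step 3: the expected number of trials.}
Each good time $s$ is of one of two kinds.
\begin{itemize}
\item
A round starts at $s$ and produces no long trial. Then at least $n$ active squares are examined. Each of them has a short trial alive at every time in $[s,s+m)$. So the lifetimes of the short trials in this round add up to at least $nm$.
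\item
The round that starts at $s$ produces a long trial, or a long trial from an earlier round is alive at time $s$. A long trial with lifetime $\ell$ accounts for at most
\begin{align}
2+\frac{\min\{\ell,t_1\}}{2m}\le\frac{3\min\{\ell,t_1\}}m
\end{align}
grid times in this way.
\end{itemize}
Consequently,
\begin{align}\label{eq:count}
\#\{\text{good times}\}\le\sum_{h=1}^N\psi(\ell(v_h)),&&
\psi(\ell)=\frac\ell{nm}\,1_{\{\ell\le m\}}+\frac{3\min\{\ell,t_1\}}m\,1_{\{\ell>m\}}.
\end{align}
For the lifetime $\ell$ of a fixed vertex, we have $\mE[\ell\,1_{\{\ell\le m\}}]\le G\le n$. Also
\begin{align}
\mE\big[\min\{\ell,t_1\}\,1_{\{\ell>m\}}\big]=m\theta_m+\sum_{u=m}^{t_1-1}\theta_u\le2\sum_{u=m/2}^{t_1-1}\theta_u\le2(a_i+a_{i+1}).
\end{align}
By \eqref{eq:ai}, it follows that $\mE\psi(\ell)\le7(a_i+a_{i+1})/m$. Taking expectations in \eqref{eq:count}, and using \eqref{eq:wald} and \eqref{eq:good}, we arrive at
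\begin{align}\label{eq:EN}
\mE N\ge\frac1{8400}\cdot\frac{a_{i+1}}{a_i+a_{i+1}}.
\end{align}

\medskip
\noindent\emph{Step 4: turning around.}
For a vertex $v=(y,u)$ with $u\le L$, let $D_v$ be the event that $v\conn L$ by a path in $\{x_1\ge y_1-k\}$. This event depends only on the cone of $v$, and $\mP(D_v)\ge f(k)$. Since $t_1\le L$, Step 2 shows that at most one of the events $D_{v_1},\dots,D_{v_N}$ occurs. By \eqref{eq:wald},
\begin{align}\label{eq:turn}
\mP\big(D_{v_h}\text{ occurs for some }h\le N\big)=\mE\sum_{h=1}^N1_{D_{v_h}}\ge f(k)\,\mE N.
\end{align}

Suppose that $D_{v_h}$ occurs. The trial $v_h$ is reached from $o$ before time $t_1$, and hence by a path in $\{x_1\ge-t_1\}$. So $o\conn L$ by a path in $\{x_1\ge-t_1-k\}$, and $t_1+k\le r_{i+2}$. On the other hand, $N\ge1$ implies that $U$ fails, so there is no path from $o$ to time $L$ in $\{x_1\ge-k\}$. The left-hand side of \eqref{eq:turn} is therefore at most $f(r_{i+2})-f(k)$. Since $k=r_{i-3}$, \eqref{eq:EN} and \eqref{eq:turn} give \eqref{eq:gain}.
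\QED

\begin{thebibliography}{99}
\bibitem{ab87}M. Aizenman and D.J. Barsky.
Sharpness of the phase transition in percolation models.
\emph{Commun. Math. Phys.}~\textbf{108} (1987): 489--526.

\bibitem{an84}M. Aizenman and C.M. Newman.
Tree graph inequalities and critical behavior in percolation models.
\emph{J. Stat. Phys.}~\textbf{36} (1984): 107--143.

\bibitem{bk85}J. van den Berg and H. Kesten.
Inequalities with applications to percolation and reliability.
\emph{J. Appl. Probab.}~\textbf{22} (1985): 556--569.

\bibitem{dm23}V. Dewan and S. Muirhead.
Upper bounds on the one-arm exponent for dependent percolation models.
\emph{Probab. Theory Related Fields}~\textbf{185} (2023): 41--88.

\bibitem{dct16}H. Duminil-Copin and V. Tassion.
A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model.
\emph{Commun. Math. Phys.}~\textbf{343} (2016): 725--745.

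\bibitem{dctt18}H. Duminil-Copin, V. Tassion and A. Teixeira.
The box-crossing property for critical two-dimensional oriented percolation.
\emph{Probab. Theory Related Fields}~\textbf{171} (2018): 685--708.

\bibitem{d84}R. Durrett.
Oriented percolation in two dimensions.
\emph{Ann. Probab.}~\textbf{12} (1984): 999--1040.

\bibitem{f26}Y. Feng.
Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher.
\texttt{arXiv:2612.24674}.

\bibitem{glz26}H. Guo, X. Li and Y. Zeng.
Quasi-multiplicativity and scaling relations in three-dimensional critical percolation.
\texttt{arXiv:2612.50439}.

\bibitem{h57}J.M. Hammersley.
Percolation processes: lower bounds for the critical probability.
\emph{Ann. Math. Statist.}~\textbf{28} (1957): 790--795.

\bibitem{hh13}R. van der Hofstad and M. Holmes.
The survival probability and $r$-point functions in high dimensions.
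\emph{Ann. Math.}~\textbf{178} (2013): 665--685.

\bibitem{h22}T. Hutchcroft.
On the derivation of mean-field percolation critical exponents from the triangle condition.
\emph{J. Stat. Phys.}~\textbf{189} (2022): article 6.

\bibitem{kn09}G. Kozma and A. Nachmias.
The Alexander--Orbach conjecture holds in high dimensions.
\emph{Invent. Math.}~\textbf{178} (2009): 635--654.

\bibitem{ny93}B.G. Nguyen and W.-S. Yang.
Triangle condition for oriented percolation in high dimensions.
\emph{Ann. Probab.}~\textbf{21} (1993): 1809--1844.

\bibitem{o04}G. \'Odor.
Universality classes in nonequilibrium lattice systems.
\emph{Rev. Mod. Phys.}~\textbf{76} (2004): 663--724.

\bibitem{s02}A. Sakai.
Hyperscaling inequalities for the contact process and oriented percolation.
\emph{J. Stat. Phys.}~\textbf{106} (2002): 201--211.

\bibitem{s18}A. Sakai.
Hyperscaling for oriented percolation in $1+1$ space-time dimensions.
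\emph{J. Stat. Phys.}~\textbf{171} (2018): 462--469.

\bibitem{st16}M. Sano and K. Tamai.
A universal transition to turbulence in channel flow.
\emph{Nature Phys.}~\textbf{12} (2016): 249--253.
\end{thebibliography}
\end{document}
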